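\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\begin{document}

\title[Strongly pseudoconvex deformations and free maps]{Strongly pseudoconvex deformations of generic submanifolds and free maps in the critical dimension}
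\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification.} 32V40, 57R42, 58A20, 32V35}
\thanks{{\it Keywords:} generic submanifold, Levi form, strong type, deformation, $h$-principle, free map.}

\begin{abstract}
A generic submanifold of codimension at least two in a complex manifold is a $C^1$ limit of strongly pseudoconvex ones if and only if its normal bundle has a nowhere vanishing section. In CR dimension at least two, the approximating submanifolds can also be given the least strong type that their dimensions allow, subject only to a condition on vector bundles. The proofs rest on an $h$-principle that remains valid when the degenerate jets form a hypersurface. It also yields the $h$-principle for free maps of every order $k\ge2$ in the critical dimension, on all manifolds of dimension at least two, which answers a question of Gromov.
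\end{abstract}

\maketitle

\section{Introduction}

Most theorems about real submanifolds of a complex manifold assume some form of nondegeneracy, and it is natural to ask which of these assumptions can be achieved by a small deformation. Baouendi, Rothschild and Zaitsev \cite{BRZ} proved that a generic submanifold of CR dimension $n\ge1$ and codimension $d\ge1$ is a $C^\infty$ limit of submanifolds that are finitely nondegenerate and of finite type. Their argument uses transversality, so it removes a set of degenerate jets only if its codimension exceeds $2n+d$. This leaves out the classical conditions on the Levi form. Strong pseudoconvexity fails on an open set of jets, and the vector-valued Levi form drops rank on a set of codimension $|n^2-d|+1$.

For hypersurfaces the obstruction is a maximum principle, and it persists under deformations that are only $C^1$-small (see Example~\ref{ex:hyp}). We show that codimension one is exceptional in this respect. Definitions are given in Section~\ref{s:def}.

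\begin{Thm}\label{t:spc}
Let $\tau\colon M\to X$ be a generic embedding into a complex manifold, of CR dimension $n\ge1$ and codimension $d\ge2$. Every neighborhood of $\tau$ in the Whitney $C^1$ topology contains a strongly pseudoconvex generic embedding if and only if the normal bundle of $\tau$ has a nowhere vanishing section.
\end{Thm}

Next we consider the strong type, introduced in \cite{BRZ}. A count of commutators shows that at no point can it be less than the smallest integer $k_0=k_0(n,d)\ge2$ with
\begin{equation}\label{k0}
2n\binom{n+k_0-1}{k_0-1}-n^2-2n\ \ge\ d .
\end{equation}
The bound obtained in \cite{BRZ} is given by the same inequality with $2n+2d$ on the right. It turns out that $k_0$ itself can be attained at all points at once.

\begin{Thm}\label{t:type}
Let $\tau$ be as in Theorem~\ref{t:spc}, with $n\ge2$, and suppose that its complex tangent bundle and its normal bundle are trivial. Then every Whitney $C^1$ neighborhood of $\tau$ contains a generic embedding that is strongly pseudoconvex and of strong type $k_0$ at every point.
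\end{Thm}

In Theorem~\ref{t:precise} triviality is replaced by a necessary and sufficient condition. For $d\le n^2$ the submanifolds obtained are strongly pseudoconvex and Levi generating. This is the class to which Tumanov's theory of extremal discs and his $2$-jet determination theorem apply \cite{T1,T2}.

The hardest cases are those of equality in \eqref{k0}, beginning with $d=n^2$, where the Levi form must be an isomorphism. The degenerate jets then form a hypersurface. The real counterpart of this situation is a well-known problem. A map of an $m$-manifold into $\R^q$ is {\em $k$-free} if its partial derivatives of orders $1,\dots,k$ are linearly independent at each point. For $k=2$ these are the free maps of Nash's theory of isometric embeddings. Such a map can exist only if $q\ge\binom{m+k}{k}-1$, and equality defines the {\em critical dimension}. The $h$-principle for free maps holds above the critical dimension, by Gromov and Eliashberg \cite{GE}, and on open manifolds, by Gromov. It fails for closed curves in the plane. Gromov \cite[\S1.1.4]{G} asked what happens in the critical dimension for closed manifolds of dimension $m\ge2$, starting with maps of the $2$-torus into $\R^5$. We prove the following.

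\begin{Thm}\label{t:free}
Let $M$ be a manifold of dimension $m\ge2$, let $k\ge2$, and let $q\ge\binom{m+k}{k}-1$. Denote by $\cF^k\subset J^k(M,\R^q)$ the set of jets of $k$-free maps. Then $f\mapsto j^kf$ is a weak homotopy equivalence from the space of $k$-free maps $M\to\R^q$ to the space of sections of $\cF^k$.

In particular, $M$ has a $k$-free map in the critical dimension if and only if the bundle $TM\oplus\Sym^2TM\oplus\dots\oplus\Sym^kTM$ is trivial. This is the case for every stably parallelizable $M$.
\end{Thm}

Free maps in the critical dimension were recently constructed on closed surfaces and on tori of low dimension by De Leo \cite{DL}. We know of no earlier $h$-principle for closed manifolds in this dimension, in the real or in the CR setting. For related $h$-principles on nondegenerate distributions, obtained by convex integration, see Mart\'\i nez-Aguirre--del Pino \cite{MP} and Jovanovic--Zelenko \cite{JZ}.

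Theorem~\ref{t:spc} follows from an explicit form of Gromov's convex integration \cite{G}. That method does not apply in the critical dimension, because the relevant determinant is affine in each principal direction, so that a one-dimensional corrugation cannot change its average. Instead we modify one normal component at a time, as in the removal of singularities \cite{GE}. This leads to a linear differential inequality for a scalar function. The main point is that the inequality becomes solvable after a small perturbation of the other components, through a resonance of three waves. The fact that three waves can change the average of such a determinant goes back to Ball--Currie--Olver \cite{BCO} and underlies \v Sver\'ak's example \cite{S}; here we need positivity at every point. A periodic model solution is also the starting point of the recent counterexamples to the Loewner and Carath\'eodory conjectures, for which see \cite{AU}.

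Section~\ref{s:def} contains the definitions and the precise statements. In Section~\ref{s:rel} we formulate the general $h$-principle from which all our results follow. The three waves are constructed in Section~\ref{s:waves} and assembled in Section~\ref{s:sub}, and the $h$-principle is proved in Section~\ref{s:proof}. The CR theorems are deduced in Section~\ref{s:CR}, and Theorem~\ref{t:free} in Section~\ref{s:free}. Section~\ref{s:rem} contains examples showing that the hypotheses are needed.

\section{Definitions and precise results}\label{s:def}

Manifolds have no boundary, and all maps and bundles are smooth. Let $X$ be a complex manifold of dimension $n+d$ with complex structure $J$, and let $\dim M=2n+d$. An immersion $\tau\colon M\to X$ is {\em generic} if $d\tau(TM)+Jd\tau(TM)=\tau^*TX$. Its complex tangent bundle $H\subset TM$ then has complex rank $n$, and its normal bundle $\cN=\tau^*TX/d\tau(TM)$ has real rank $d$. The map $J\,d\tau$ induces an isomorphism $TM/H\to\cN$.

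For $(1,0)$ vector fields $L_1,\dots,L_l$ on $M$, consider the commutator
\begin{equation}\label{comm}
Y=[L_1,[L_2,\dots,[L_{l-1},\bar L_l]\dots]].
\end{equation}
Let $\cN_l\subset\cN$ be the real subspace, at each point, whose complexification is spanned by the classes of $Jd\tau(Y)$ and their conjugates, for all such commutators of length at most $l$. Thus $\cN_1=0$. Following \cite{BRZ}, $\tau$ is of {\em strong type $k$} at a point if $k$ is the least integer with $\cN_k=\cN$ there. The Bloom--Graham type is then at most $k$.

In holomorphic coordinates $Z$ on $X$, regard $\tau$ as a vector-valued function. The $(1,0)$ fields annihilate $\bar Z\circ\tau$ and the $(0,1)$ fields annihilate $Z\circ\tau$. In the expansion of \eqref{comm}, the only monomial ending in $\bar L_l$ is $L_1\cdots L_{l-1}\bar L_l$. Hence
\begin{equation}\label{deriv}
L_1\cdots L_{l-1}\bar L_l\,\tau=\tfrac12\big(d\tau(Y)+iJd\tau(Y)\big).
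\end{equation}
Modulo $\cN_{l-1}$, the class of \eqref{deriv} in $\C\otimes\cN$ is tensorial in all the fields, by the Leibniz rule. It is symmetric in $L_1,\dots,L_{l-1}$, since the $(1,0)$ fields are closed under brackets. Let $V_l\subset\Sym^lTM$ be the real subbundle whose complexification is spanned by the symmetric products $L_1\cdots L_{l-1}\bar L_l$ and their conjugates. We obtain, at each point, real linear maps
$$
\Lambda_l\colon V_l\to\cN/\cN_{l-1},\qquad l\ge2,
$$
with image $\cN_l/\cN_{l-1}$. We have $\rank V_2=n^2$, and $\rank V_l=2n\binom{n+l-2}{l-1}$ for $l\ge3$. The left-hand side of \eqref{k0} is the sum of the ranks of $V_2,\dots,V_{k_0}$.

The map $\Lambda_2$ is the {\em Levi form}. If $\rho$ is a real function vanishing on $\tau(M)$, then $d\rho(\Lambda_2(L\bar L))$ is minus the complex Hessian of $\rho$ at $d\tau(L)$. Call a linear map $F\colon V_2\to\cN$ {\em definite} if there is $\nu\in\cN^*$ with $\nu F(L\bar L)>0$ for all $L\neq0$. Injective maps are definite. The immersion $\tau$ is {\em strongly pseudoconvex} if its Levi form is definite at every point. Equivalently, it lies locally in a strongly pseudoconvex hypersurface. Such an immersion is $1$-nondegenerate in the sense of \cite{BER,BRZ}.

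\begin{Def}
A generic immersion is {\em maximally nondegenerate} if it is strongly pseudoconvex and $\Lambda_2,\dots,\Lambda_{k_0}$ have maximal rank at every point.
\end{Def}

In that case $\Lambda_l$ is injective for $l<k_0$ and $\Lambda_{k_0}$ is surjective, so the strong type is $k_0$ everywhere. The precise form of Theorem~\ref{t:type} is as follows.

\begin{Thm}\label{t:precise}
Let $\tau\colon M\to X$ be a generic immersion with $n\ge2$ and $d\ge2$. Every Whitney $C^1$ neighborhood of $\tau$ contains a maximally nondegenerate immersion if and only if one of the following holds:
\begin{enumerate}
\item $k_0=2$, and there is a bundle map $V_2\to\cN$ that is surjective and definite at every point;
\item $k_0\ge3$, and $\cN\cong V_2\oplus\dots\oplus V_{k_0-1}\oplus\cN'$ for some quotient bundle $\cN'$ of $V_{k_0}$.
\end{enumerate}
\end{Thm}

For the Levi form we also record the relative version with parameters, which contains Theorem~\ref{t:spc}.

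\begin{Thm}\label{t:param}
Let $n\ge1$ and $d\ge2$. Let $\tau_p\colon M\to X$ be a family of generic immersions parametrized by a manifold $P$, and let $F_p\colon V_2\to\cN$ be a family of definite bundle maps. Assume that $F_p$ is the Levi form of $\tau_p$ near a closed set $A\subset M\times P$. Then there is a homotopy $(\tau_{p,t},F_{p,t})$, $0\le t\le1$, of such families, starting at $(\tau_p,F_p)$ and constant near $A$, such that $F_{p,1}$ is the Levi form of $\tau_{p,1}$. The immersions $\tau_{p,t}$ can be taken arbitrarily close to $\tau_p$ in the Whitney $C^1$ topology. If the $F_p$ have maximal rank everywhere, the same can be required of the $F_{p,t}$.
\end{Thm}

The following consequences have no analogue for hypersurfaces.

\begin{Cor}\label{cor}
\begin{enumerate}
\item Every compact orientable generic submanifold of codimension two in $\C^N$, $N\ge3$, is a $C^1$ limit of strongly pseudoconvex ones.
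\item For $n\ge2$ and $d\ge2$, every parallelizable manifold of dimension $2n+d$ has a maximally nondegenerate immersion into $\C^{n+d}$.
\end{enumerate}
\end{Cor}

For $d=n^2$, part (2) puts a free CR structure, in the sense of Schmalz--Slov\'ak \cite{SS}, on every parallelizable manifold of dimension $n^2+2n\ge8$.

\section{Quasilinear relations}\label{s:rel}

Let $W=M\times P$, where $P$ is a manifold of parameters. Jets, derivatives and $C^l$ norms are taken along $M$, and $TM$ also denotes the pull-back of $TM$ to $W$. Let $E$ and $V$ be real vector bundles over $W$ of ranks $e$ and $s$. Fix $k\ge2$ and an open neighborhood $\cO$ of the zero section in $J^{k-1}E$.

A {\em quasilinear operator of order $k$} assigns smoothly to each $k$-jet $j$ of a section of $E$, with underlying $(k-1)$-jet $j'\in\cO$, an element $\Phi(j)\in\Hom(V,E)$, in such a way that
\begin{equation}\label{ql}
\Phi(j+S)=\Phi(j)+S\circ\iota(j'),\qquad S\in\Hom(\Sym^kTM,E).
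\end{equation}
Here $\iota(j')\colon V\to\Sym^kTM$ is an injective linear map depending smoothly on $j'$. For $\xi\in T^*M$ and $C\in V$ we put
$$
\sigma(\xi)=\xi^k\circ\iota\in V^*,\qquad p_C(\xi)=\sigma(\xi)(C),\qquad V^+=\{C\neq0:\ p_C\ge0\}.
$$
These objects depend on $j'$. If $C\ne0$, then $p_C$ is a nonzero homogeneous polynomial of degree $k$.

We call $F\in\Hom(V,E)$ {\em definite} (at $j'$) if there is $\nu\in E^*$ such that $\nu F>0$ on $V^+$. This inequality is an open condition on $(j',\nu,F)$, and it is convex in $\nu$. Since $V^+\cup\{0\}$ is a closed convex cone containing no line, every injective $F$ is definite. We shall use two hypotheses.
\begin{enumerate}
\item[(A)] Either $V^+$ is empty for all $j'\in\cO$, or $e\ge2$ and $V^+$ is nonempty for all $j'\in\cO$.
\item[(B)] For every $j'\in\cO$ there is a $2$-plane $\Pi\subset T^*M$ such that every homogeneous polynomial of degree $k$ on $\Pi$ is the restriction of some $p_C$.
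\end{enumerate}

A {\em pair} $(u,S)$ consists of a section $u$ of $E$ whose $(k-1)$-jets lie in $\cO$ and a section $S$ of $\Hom(\Sym^kTM,E)$. Its {\em value} is $F(u,S)=\Phi(j^ku+S)$. Because $\iota$ is injective, every section of $\Hom(V,E)$ is the value of a pair $(0,S)$, and $S$ can be taken to vanish wherever that section equals $\Phi(0)$.

\begin{Thm}\label{t:main}
Assume {\rm(A)}. Let $(0,S)$ be a pair whose value is everywhere definite, and let $S$ vanish near a closed set $A\subset W$.
\begin{enumerate}
\item There is a homotopy of pairs $(u_t,S_t)$ with definite values, vanishing near $A$, such that $(u_0,S_0)=(0,S)$ and $S_1=0$.
\item If {\rm(B)} also holds and $F(0,S)$ has maximal rank everywhere, the homotopy can be chosen so that all $F(u_t,S_t)$ have maximal rank everywhere.
\end{enumerate}
\end{Thm}

As $\cO$ may be shrunk beforehand, $u_t$ can be made arbitrarily small in the Whitney $C^{k-1}$ topology.

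The nonlinearity of $\Phi$ enters the proof only as follows. Fix a pair $(u,S)$ and a coordinate ball in $W$ over which the bundles are trivialized. For a vector-valued function $y$ on the ball, put
$$
Dy=\partial^ky\circ\iota(j^{k-1}u).
$$
Suppose that $y$ runs through a sequence of sections of $E$ that are supported in a fixed compact set, are bounded in $C^k$, and tend to $0$ in $C^{k-1}$. Then \eqref{ql} gives
\begin{equation}\label{pert}
F(u+y,S-S')=F(u,S)+Dy-S'\circ\iota(j^{k-1}u)+o(1),
\end{equation}
uniformly for bounded $S'$ supported in that compact set.

\section{Three resonant waves}\label{s:waves}

In this section the coefficients are constant. Thus $V$ is a normed vector space, $\iota\colon V\to\Sym^k\R^m$ is a fixed injection satisfying (B), and $Dy=\partial^ky\circ\iota$. For a real function $w$ we have $Dw\in V^*$, and for a $V$-valued function $v$ we have $Dv\in\End V$. A {\em trigonometric polynomial} is a finite linear combination of functions $\cos(\theta\cdot x+\mathrm{const})$; the frequencies $\theta$ are arbitrary.

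If $w$ is a trigonometric polynomial, $Dw(C)$ has mean value zero and so cannot be positive. The next lemma shows that this obstruction disappears after a small perturbation of $C$ of a special form.

\begin{Lem}\label{l:seed}
Suppose that $p_C$ takes both signs. For every $\delta\in(0,1)$ there are trigonometric polynomials $v\colon\R^m\to V$ and $w\colon\R^m\to\R$ such that, on $\R^m$,
$$
\|Dv\|\le\delta,\qquad Dw\big((I+Dv)^{-1}C\big)\ge1 .
$$
\end{Lem}

\begin{proof}
We first choose the frequencies. The planes with the property in (B) form a nonempty Zariski open set. Hence $p_C$ takes both signs on one of them, say $\Pi$. Take a basis $\xi,\eta$ of $\Pi$ with $p_C(\xi)=0$. Then $p_C(\eta+t\xi)$ is a nonzero polynomial in $t$ of degree less than $k$. If $k=2$ it is not constant, since $p_C$ changes sign on $\Pi$.

By (B), every polynomial of degree less than $k$ has the form $p_Y(\eta+t\xi)$ with $p_Y(\xi)=0$. We can therefore choose $Y\in V$ with $p_Y(\xi)=0$ such that the rational function
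$$
r(t)=\frac{p_Y(\eta+t\xi)}{p_C(\eta+t\xi)}
$$
is not affine. Indeed, take the numerator to be $1$ if the denominator is not constant, and $t^2$ otherwise.

A periodic rational function is constant. So if $(r(t)-r(t-1))^2$ had period $1$, then $r(t)-r(t-1)$ would be constant and $r$ would be affine. Consequently $|r(t)-r(t-1)|\neq|r(t+1)-r(t)|$ for all but finitely many $t$. Replacing $\eta$ by a suitable $\eta+t\xi$, and $\xi$ by $-\xi$ if necessary, we obtain
\begin{equation}\label{choice}
|r(0)-r(-1)|>|r(0)-r(1)|,\qquad p_C(\eta+\tfrac j2\xi)\neq0\quad(j=0,\pm1,\pm2).
\end{equation}
Choose $X\in V$ with $p_X(\xi)=2$.

For a covector $\theta$ put $e_\theta(x)=\cos(\theta\cdot x-k\pi/2)$, so that $De_\theta=\cos(\theta\cdot x)\,\sigma(\theta)$. For $j=0,\pm1$ write
$$
\eta_j=\eta+j\xi,\quad c_j=\cos(\eta_j\cdot x),\quad \tau_j=\frac{\sigma(\eta_j)}{p_C(\eta_j)},\quad f_j=\frac{e_{\eta_j}}{p_C(\eta_j)},
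$$
and let $c=\cos(\xi\cdot x)$. Then
$$
Df_j=c_j\tau_j,\qquad \tau_j(C)=1,\qquad\tau_j(Y)=r(j),\qquad 2cc_0=c_1+c_{-1}.
$$
With a small $\eps>0$ and a trigonometric polynomial $w_2$ still to be chosen, set
$$
v=\eps(f_0X+f_{-1}Y),\qquad w=e_\xi+\eps(f_1+f_{-1})+\eps^2w_2 .
$$
Thus $Dv=\eps T$, where $TZ=c_0\tau_0(Z)X+c_{-1}\tau_{-1}(Z)Y$. In particular
$$
TC=c_0X+c_{-1}Y,\qquad c\,\sigma(\xi)(TZ)=(c_1+c_{-1})\,\tau_0(Z).
$$
We apply $Dw=c\,\sigma(\xi)+\eps(c_1\tau_1+c_{-1}\tau_{-1})+\eps^2Dw_2$ to
$$
(I+Dv)^{-1}C=C-\eps TC+\eps^2T^2C+O(\eps^3).
$$
The term of order $0$ is $c\,p_C(\xi)=0$. The coefficient of $\eps$ is $(c_1+c_{-1})-c\,\sigma(\xi)(TC)=0$. The coefficient of $\eps^2$ is
\begin{equation}\label{second}
Dw_2(C)+\sum_{j=\pm1}c_j\,(\tau_0-\tau_j)(c_0X+c_{-1}Y).
\end{equation}
Now
$$
2c_ic_j=\cos\big((i-j)\xi\cdot x\big)+\cos\big((2\eta+(i+j)\xi)\cdot x\big).
$$
By \eqref{choice}, $p_C$ does not vanish at the frequencies $2\eta+(i+j)\xi$. Hence $w_2$ can be chosen to cancel all the terms with these frequencies. Twice the expression \eqref{second} then equals
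$$
\big(r(0)-r(-1)\big)+\big(r(0)-r(1)\big)\cos(2\xi\cdot x)+(2\tau_0-\tau_1-\tau_{-1})(X)\cos(\xi\cdot x).
$$
Multiplying $Y$ by a real constant multiplies $r$ by the same constant and does not affect the last term. In view of \eqref{choice}, we can choose this constant so that \eqref{second} is at least $2$ everywhere. All the functions involved are bounded. So for small $\eps$ we have $\|Dv\|\le\delta$ and $Dw((I+Dv)^{-1}C)\ge\eps^2$. It remains to divide $w$ by $\eps^2$.
\end{proof}

\section{Subsolutions on compact sets}\label{s:sub}

We now pass to variable coefficients. Let $B$ be an open subset of $\R^m\times\R^a$, with points $x=(x',x'')$, where $x''$ is the parameter. Let $\iota(x)\colon V\to\Sym^k\R^m$ be a smooth family of injections satisfying (B), and put $Dy=\partial_{x'}^ky\circ\iota(x)$.

\begin{Pro}\label{p:sub}
Let $K\subset B$ be compact, and let $C\colon B\to V$ be a smooth map such that $p_C$ takes both signs at every point of $K$. For every $\delta\in(0,1)$ there is a sequence of smooth functions $(v,w)\colon B\to V\times\R$, supported in a fixed compact set, bounded in $C^k$ and tending to $0$ in $C^{k-1}$, such that
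\begin{equation}\label{sub}
\|Dv\|\le\delta,\qquad Dw\big((I+Dv)^{-1}C\big)\ge\mathbf 1_K-o(1)
\end{equation}
uniformly on $B$. Here $\mathbf 1_K$ is the characteristic function of $K$.
\end{Pro}

Two copies of the waves of Lemma~\ref{l:seed} would interfere if their supports met. We therefore first solve the inequality near a fine grid, without using $v$, and then place the waves in the disjoint cells of the grid.

\begin{proof}
{\em The directions of the grid.} At a point of $K$, the linear functions $\phi$ on $\R^{m+a}$ with $p_C(d_{x'}\phi)\neq0$ form a dense open set, which contains a basis. Hence we can find finitely many functions $\rho_i\in C_0^\infty(B)$ with $0\le\rho_i\le1$ such that the interiors of the sets $\{\rho_i=1\}$ cover $K$, and for each $i$ a basis $(\phi_{ij})_j$ of linear functions and signs $s_{ij}=\pm1$ such that $s_{ij}\,p_C(d_{x'}\phi_{ij})>0$ on $\supp\rho_i$. After decreasing $\delta$, there is $\mu>0$ with
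\begin{equation}\label{margin}
s_{ij}\,\sigma(d_{x'}\phi_{ij})\big((I+T)^{-1}C\big)\ge\mu\quad\text{on }\supp\rho_i\quad\text{whenever }\|T\|\le\delta .
\end{equation}

{\em The waves.} Apply Lemma~\ref{l:seed} with $\delta/3$ and with the coefficients frozen at a point of $K$, and double the resulting $w$. The derivatives of trigonometric polynomials are bounded, so the inequalities persist, with a small loss, for the coefficients at nearby points. We obtain finitely many open sets $U_\alpha\Subset B$ covering $K$, and trigonometric polynomials $v_\alpha,w_\alpha$ on $\R^m$, with the following property. For all $x\in U_\alpha$ and $z\in\R^m$, the endomorphism $T=\partial^kv_\alpha(z)\circ\iota(x)$ satisfies
\begin{equation}\label{cell}
\|T\|\le\delta/2,\qquad \big(\partial^kw_\alpha(z)\circ\iota(x)\big)\big((I+T)^{-1}C(x)\big)\ge1 .
\end{equation}

{\em The grid.} Choose $R>0$ such that each ball of radius $R$ centered in $K$ lies in some $U_\alpha$ and in some set $\{\rho_i=1\}$. Fix $\ell>0$ so small that, for every $i$, the hyperplanes $\phi_{ij}\in\ell\Z$ cut $\R^{m+a}$ into parallelepipeds of diameter less than $R$.

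Let $b$ be a smooth $\ell$-periodic function with $0\le b\le1$, equal to $1$ near $\ell\Z$, and with small mean value $\bar b$. Let $h$ be the $\ell$-periodic function of mean zero with $h^{(k)}=b-\bar b$. Its $C^{k-1}$ norm is $O(\bar b)$. Put
$$
w'=\mu^{-1}\sum_{i,j}s_{ij}\,\rho_i\,h(\phi_{ij}).
$$
As $\bar b\to0$, these functions are bounded in $C^k$ and tend to $0$ in $C^{k-1}$. By \eqref{margin},
\begin{equation}\label{grid}
Dw'\big((I+T)^{-1}C\big)\ge\sum_{i,j}\rho_i\,b(\phi_{ij})-O(\bar b)\quad\text{whenever }\|T\|\le\delta .
\end{equation}
Let $G$ be the interior of the set where the last sum is at least $1$.

Let $x\in K\setminus G$, and choose $i$ such that $\rho_i=1$ on the ball of radius $R$ about $x$. The boundary of the parallelepiped of the $i$-th grid containing $x$ lies in $G$. Thus $x$ has a neighborhood in $K\setminus G$ that is open and closed and lies in some $U_\alpha$. It follows that $K\setminus G$ is a finite disjoint union of compact sets $K_l\subset U_{\alpha(l)}$.

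{\em Conclusion.} Choose functions $\chi_l,\tilde\chi_l\in C_0^\infty(U_{\alpha(l)})$ with values in $[0,1]$, such that $\chi_l=1$ on $K_l$, $\tilde\chi_l=1$ on $\supp\chi_l$, and the supports of the $\tilde\chi_l$ are disjoint. Set
$$
v=\lambda^{-k}\sum_l\tilde\chi_l\,v_{\alpha(l)}(\lambda x'),\qquad
w''=\lambda^{-k}\sum_l\chi_l\,w_{\alpha(l)}(\lambda x').
$$
As $\lambda\to\infty$ with $b$ fixed, $v$ and $w''$ tend to $0$ in $C^{k-1}$. Up to errors $O(1/\lambda)$, their $k$-th derivatives are obtained by differentiating the waves only. For large $\lambda$ these derivatives therefore have a bound independent of $b$, and \eqref{cell} gives
$$
\|Dv\|\le\delta,\qquad Dw''\big((I+Dv)^{-1}C\big)\ge\sum_l\chi_l-O(1/\lambda).
$$
Add this to \eqref{grid} with $T=Dv$, and put $w=w'+w''$. Letting $\bar b\to0$, and taking $\lambda$ large enough for each $b$, we obtain \eqref{sub}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

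In Steps 1 and 3 we write $S$ as a locally finite sum of elementary terms and remove them one at a time. Each term has compact support in a coordinate ball, and the balls form a locally finite family that misses a neighborhood of $A$. Each removal is a homotopy supported in the corresponding ball. A compact set is affected by finitely many of them, so they can be concatenated into a smooth homotopy. It thus suffices to describe the removal of one term. We denote the current pair by $(u,S)$ and its value by $F$.

\subsection{Step 1: definiteness}
We prove (1). If $V^+$ is empty, every value is definite and we take $(0,(1-t)S)$. So let $V^+$ be nonempty and $e\ge2$. The $k$-th powers of linear forms span all symmetric $k$-linear forms. We may therefore take the elementary terms to be $b\otimes(d\phi)^k$, where $b$ is a section of $E$ and $\phi$ is a linear function of the coordinates on $M$.

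By convexity there is a section $\nu$ of $E^*$ with $\nu F>0$ on $V^+$, and it vanishes nowhere. On the ball, choose a section $\nu'$ of $E^*$ pointwise independent of $\nu$. For small $\kappa>0$ the sections $\nu_\pm=\nu\pm\kappa\nu'$ are independent, and $\nu_\pm F>0$ on $V^+$ over $\supp b$. We can then write
$$
b=b_++b_-,\qquad\nu_+(b_+)=0,\qquad\nu_-(b_-)=0,
$$
with $b_\pm$ supported in $\supp b$.

Let $h_+$ and $h_-$ be smooth $1$-periodic functions with mean value $1$ and disjoint supports. Let $H_\pm$ be periodic functions with $H_\pm^{(k)}=1-h_\pm$, and put
$$
y=\lambda^{-k}\big(H_+(\lambda\phi)\,b_++H_-(\lambda\phi)\,b_-\big).
$$
By \eqref{pert}, as $\lambda\to\infty$, the pair $(u+ty,\,S-t\,b\otimes(d\phi)^k)$, $0\le t\le1$, has the value
$$
F_t=F-t\big(h_+(\lambda\phi)\,b_++h_-(\lambda\phi)\,b_-\big)\otimes\sigma(d\phi)+o(1).
$$
At a point where $h_-(\lambda\phi)=0$ we have $\nu_+F_t=\nu_+F+o(1)$. At every other point $h_+(\lambda\phi)=0$ and $\nu_-F_t=\nu_-F+o(1)$. Hence $F_t$ is definite for large $\lambda$. This removes the term and proves (1).

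\subsection{Step 2: reductions}
We turn to (2). Suppose first that $e>s$. Write $E=E_1\oplus E_2$, where $E_1$ is the image of $F(0,S)$, and split $S=S^1+S^2$ accordingly. The $E_1$-component of $\Phi$, restricted to sections of $E_1$, is quasilinear with the same $\iota$. It satisfies (A), because (B) implies $s\ge3$. If $(u_t,S^1_t)$ is a homotopy as in (2) for this operator, then the values of $(u_t,S^1_t+(1-t)S^2)$ are injective, hence definite. We may thus assume $e\le s$, so that maximal rank means surjectivity.

We claim that the given pair can be joined, through pairs with definite surjective values vanishing near $A$, to a pair $(u,S)$ for which there is a section $\nu$ of $E^*$ with
\begin{equation}\label{red}
\nu F(u,S)>0\ \text{ on }V^+,\qquad \nu\circ S=0 .
\end{equation}
If $V^+$ is empty, take $\nu=0$. Otherwise let $(u_t,S_t)$ be the homotopy of Step 1 and let $G_t$ be its values. Choose a smooth family $\nu_t$, independent of $t$ near $A$, such that $g_t=\nu_tG_t$ is positive on $V^+$. Both $\nu_t$ and $g_t$ vanish nowhere. By homotopy lifting there are smooth families of automorphisms $Q_t$ of $E$ and $R_t$ of $V$, equal to the identity for $t=0$ and near $A$, with
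$$
\nu_tQ_t=\nu_0,\qquad g_0R_t=g_t .
$$
The maps $F_t=Q_tG_0R_t$ are surjective and satisfy $\nu_tF_t=g_t$. Let $\pi_t$ be a smooth family of left inverses of $\iota(j^{k-1}u_t)$. The pairs
$$
\big(u_t,\ S_t+(F_t-G_t)\circ\pi_t\big)
$$
start at $(0,S)$, vanish near $A$, and have the values $F_t$. Since $S_1=0$ and $\nu_1(F_1-G_1)=0$, the last of them satisfies \eqref{red} with $\nu=\nu_1$.

\subsection{Step 3: maximal rank}
From now on $\nu$ is fixed. By \eqref{red}, we may take the elementary terms of $S$ to be $a\otimes\Gamma$. Here $a$ is a nowhere vanishing section of $\ker\nu$ over a coordinate ball $B$, and $\Gamma$ is a symmetric $k$-form with compact support $K\subset B$. We remove such a term while keeping the value surjective and preserving \eqref{red}.

Put $\beta=\Gamma\circ\iota(j^{k-1}u)$, a section of $V^*$. Since $F$ is surjective, there is a section $C$ of $V$ over $B$ with $FC=a$. Then $C\ne0$ and $\nu FC=0$, so neither $C$ nor $-C$ lies in $V^+$. In other words, $p_C$ takes both signs at every point, and Proposition~\ref{p:sub} applies. We apply it on a relatively compact neighborhood $B'$ of $K$ in $B$. Fix $\delta<1$ so small that $\nu F(I+T)>0$ on $V^+$ over $\overline{B'}$ whenever $\|T\|\le\delta$. Fix $\Lambda>0$ with
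$$
\big|\beta\big((I+T)^{-1}C\big)\big|\le\Lambda\quad\text{on }K\quad\text{whenever }\|T\|\le\delta .
$$
Let $(v,w)$ be the sequence given by the proposition, and consider the two successive homotopies
\begin{equation}\label{hom}
(u+tFv,\ S),\qquad (u+Fv+t\Lambda wa,\ S-t\,a\otimes\Gamma),\qquad0\le t\le1 .
\end{equation}
The sections $F$ and $a$ are fixed, while $v$ and $w$ tend to $0$ in $C^{k-1}$. So $D(Fv)=F\,Dv+o(1)$ and $D(wa)=a\otimes Dw+o(1)$. By \eqref{pert}, the values of the pairs \eqref{hom} have the form $F\circ G+o(1)$, where respectively
$$
G=I+t\,Dv,\qquad G=I+Dv+t\,C\otimes(\Lambda Dw-\beta).
$$
In the second case,
$$
\det G=\det(I+Dv)\,\Big(1+t(\Lambda Dw-\beta)\big((I+Dv)^{-1}C\big)\Big).
$$
By \eqref{sub} and the choice of $\Lambda$, the second factor is at least $1-o(1)$. Thus in both cases $G$ stays in a fixed compact subset of $GL(V)$, and $F\circ G+o(1)$ is surjective far enough along the sequence. Finally, since $\nu FC=0$, the covector $\nu FG$ equals $\nu F(I+T)$ with $\|T\|\le\delta$. So the positivity in \eqref{red} persists. The remaining terms of $S$ are unchanged. This removes $a\otimes\Gamma$ and completes the proof of Theorem~\ref{t:main}. \qed

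\section{Proof of Theorems~\ref{t:spc}, \ref{t:type}, \ref{t:precise} and \ref{t:param}}\label{s:CR}

We first check that the maps $\Lambda_l$ fit the setting of Section~\ref{s:rel}. Let $l\ge2$, and let $\tau$ be a generic immersion, or a family of them, for which $\Lambda_2,\dots,\Lambda_{l-1}$ are injective. For $l=2$ this is no condition. Choose a subbundle $E\subset\tau^*TX$ that projects isomorphically onto $\cN/\cN_{l-1}$. For a section $u$ of $E$, put $\tau_u=\exp_\tau u$, using any Riemannian metric on $X$.

If $j^{l-1}u$ lies in a small neighborhood $\cO$ of the zero section, then $\tau_u$ is a generic immersion with the same injectivity properties. The differential of $\exp$ along $E$ identifies $E$ with the bundle $\cN/\cN_{l-1}$ of $\tau_u$. The complex tangent space of $\tau_u$ depends only on $j^1u$. We identify it with $H$ by a complex linear isomorphism that depends smoothly on $j^1u$ and is the identity at the zero jet. This gives injections $\iota\colon V_l\to\Sym^lTM$. The map $\Lambda_l$ of $\tau_u$ then becomes a section $\Phi$ of $\Hom(V_l,E)$.

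\begin{Lem}\label{l:CR}
The operator $\Phi$ is quasilinear of order $l$. For $l=2$ the set $V^+$ is nonempty and the two notions of definiteness agree. For $l\ge3$ the set $V^+$ is empty. If $n\ge2$, then {\rm(B)} holds.
\end{Lem}

\begin{proof}
Take local $(1,0)$ fields for $\tau_u$ whose coefficients are smooth functions of $j^1u$. By the Leibniz rule,
$$
L_1\cdots L_{l-1}\bar L_l\,\tau_u=\partial^l\tau_u(L_1,\dots,L_{l-1},\bar L_l)+d\tau_u(Y')+\Psi,
$$
where $Y'$ is a complex tangent vector to $M$ and $\Psi$ depends only on $j^{l-1}u$. The second term vanishes in the normal bundle. In the first, $\partial^l\tau_u$ equals $d\exp(\partial^lu)$ up to a function of $j^{l-1}u$. This proves \eqref{ql}.

Let $\zeta_1,\dots,\zeta_n$ be the values of a real covector on a basis of $(1,0)$ vectors. The polynomials $p_C$ are exactly the real parts of the complex linear combinations of the monomials $\zeta^\alpha\bar\zeta_j$ with $|\alpha|=l-1$. For $l=2$ they are the Hermitian forms in $\zeta$, and $V^+$ consists of the nonzero sums of elements $L\bar L$. For $l\ge3$ they have mean value zero on each circle $\{e^{it}\zeta\}$, so $V^+$ is empty. If $n\ge2$, take a plane of covectors on which $\zeta_1,\zeta_2$ are real coordinates and the other $\zeta_j$ vanish. The restrictions of the $p_C$ to it include all monomials of degree $l$.
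\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:param}]
Apply Theorem~\ref{t:main} to $\Phi$ with $l=2$. Hypothesis (A) holds because $e=d\ge2$. For $n\ge2$ the last assertion follows from part (2) of that theorem. For $n=1$ a definite map already has maximal rank.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:spc}]
If $a$ is a nowhere vanishing section of $\cN$, choose a Hermitian metric on $H$ and define $F(L\bar L)=|L|^2a$. This map is definite, and Theorem~\ref{t:param} applies. The resulting immersion is an embedding, since embeddings are open in the Whitney $C^1$ topology \cite{H}. Conversely, for a strongly pseudoconvex immersion the covectors $\nu$ form a convex set at each point, so $\cN^*$ has a nowhere vanishing section. Immersions that are sufficiently $C^1$-close have isomorphic normal bundles.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:precise} and \ref{t:type}]
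For a maximally nondegenerate immersion, the maps $\Lambda_l$ show that (1) or (2) holds. These conditions pass to $C^1$-close immersions, which have isomorphic bundles $H$ and $\cN$. This proves necessity.

In case (1), sufficiency follows from Theorem~\ref{t:param}. In case (2) we treat $l=2,\dots,k_0$ in turn. Suppose that $\Lambda_2,\dots,\Lambda_{l-1}$ are injective and
$$
\cN/\cN_{l-1}\cong V_l\oplus\dots\oplus V_{k_0-1}\oplus\cN' .
$$
If $l<k_0$, let $F\colon V_l\to\cN/\cN_{l-1}$ be the inclusion. If $l=k_0$, let $F$ be the quotient map onto $\cN'$. In both cases $F$ is definite and has maximal rank. By Lemma~\ref{l:CR} and Theorem~\ref{t:main}, there is a deformation of $\tau$, arbitrarily small in $C^{l-1}$, after which $\Lambda_l$ is homotopic to $F$ through maps of maximal rank. The maps $\Lambda_2,\dots,\Lambda_{l-1}$ remain injective. Homotopic bundle injections have isomorphic cokernels, so for $l<k_0$ the induction continues. At the end $\Lambda_2$ is injective, hence definite, and the immersion is maximally nondegenerate.

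If $H$ and $\cN$ are trivial, then (1) or (2) holds by the definition of $k_0$. In case (1), one takes $d$ linearly independent constant Hermitian forms, the first of them positive definite. This gives Theorem~\ref{t:type}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In (1), the normal bundle is oriented and of rank two. Its Euler class vanishes because the submanifold is compact and embedded in $\C^N$. So it is trivial, and Theorem~\ref{t:spc} applies.

For (2) we use the $h$-principle for generic immersions \cite{G,JL}: every injective bundle map $TM\to M\times\C^{n+d}$ with generic image is homotopic, through such maps, to the differential of a generic immersion. Starting from $TM\cong M\times(\C^n\oplus\R^d)$, we obtain a generic immersion with trivial $H$ and $\cN$. Now apply Theorem~\ref{t:precise}.
\end{proof}

\section{Proof of Theorem~\ref{t:free}}\label{s:free}

It suffices to prove the following. Let $\gamma$ be a smooth family of sections of $\cF^k$, parametrized by $P=\R^a$, that is holonomic near a closed set $A\subset M\times P$. Then $\gamma$ is homotopic, by a homotopy constant near $A$, to a holonomic family.

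For $l\le k$ the projection $\cF^k\to\cF^l$ is a fiber bundle. So a homotopy of the $l$-jet part of $\gamma$ that is constant near $A$ lifts to such a homotopy of $\gamma$. We make the $l$-jet part holonomic by induction on $l$. For $l=1$ this is the Smale--Hirsch theorem, which says that immersions of an $m$-manifold into $\R^q$, $q>m$, satisfy the relative $h$-principle with parameters (see \cite{EM}).

Let $l\ge2$, and suppose that the $l$-jet part of $\gamma$ is $j^lf+S$. Here $f$ is a family of $(l-1)$-free maps, and $S$ is a section of $\Hom(\Sym^lTM,\R^q)$ vanishing near $A$. Let $O(f)\subset\R^q$ be the bundle spanned by the derivatives of $f$ of orders $1,\dots,l-1$, and let $E$ be its orthogonal complement. The $O(f)$-component of $S$ does not affect freeness, and we remove it by a linear homotopy.

For a section $u$ of $E$ that is small in $C^{l-1}$, the bundle $E$ is still a complement to $O(f+u)$. Let $\Phi(j^lu)\colon\Sym^lTM\to E$ be the $l$-th derivative of $f+u$ modulo $O(f+u)$. This operator is quasilinear, with $V=\Sym^lTM$ and $\iota$ the identity. The jet $j^l(f+u)+S$ lies in $\cF^l$ exactly when $F(u,S)$ is injective. Hypothesis (B) holds because $m\ge2$. Hypothesis (A) holds because $e\ge s\ge3$, and $V^+$ is empty exactly when $l$ is odd. Since injective maps are definite, Theorem~\ref{t:main}(2) gives the required homotopy $j^l(f+u_t)+S_t$. This completes the induction.

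In the critical dimension, $\cF^k$ has a section exactly when $\bigoplus_{l=1}^k\Sym^lTM$ is trivial. If $TM\oplus\R$ is trivial, then so is
$$
\Sym^k(TM\oplus\R)=\R\oplus\bigoplus_{l=1}^k\Sym^lTM .
$$
A stably trivial bundle of rank greater than $m$ over an $m$-manifold is trivial. This proves the last assertion. \qed

\section{Remarks and examples}\label{s:rem}

We begin with the simplest case of Lemma~\ref{l:seed}, which can be checked directly.

\begin{Exa}
On $\R^2$ consider the functions
\begin{align*}
f_1&=\tfrac12x^2+\eps\cos(2x+y),\qquad f_2=\tfrac12y^2+12\eps\cos(x+y),\\
f_3&=\cos x-\eps\big(\cos(x+y)+\tfrac13\cos(3x+y)\big)+\eps^2g,
\end{align*}
where
$$
g=\tfrac34\cos(2x+2y)-\tfrac16\cos(3x+2y)-\tfrac18\cos(4x+2y)+\tfrac1{10}\cos(5x+2y).
$$
The determinant with rows $(\partial_x^2f_i,\partial_y^2f_i,\partial_x\partial_yf_i)$ equals
$$
\eps^2(3-\cos2x)+O(\eps^3).
$$
Thus $(x,y,f_1,f_2,f_3)$ is a free map into $\R^5$ for small $\eps>0$, although its last component is periodic.
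\end{Exa}

The next two examples show that neither the assumption $d\ge2$ nor the choice of topology can be improved.

\begin{Exa}\label{ex:hyp}
Write a hypersurface locally as a graph $\Im w=\phi(x)$, with $x=(z,\Re w)$, and fix a point $x_0$ and a small $c>0$. If $\phi'$ is close enough to $\phi$, then $\phi'-\phi-c|x-x_0|^2$ has a local maximum near $x_0$. There $\partial^2\phi'\le\partial^2\phi+2cI$, and the first derivatives of $\phi$ and $\phi'$ are close. For a given $1$-jet, the Levi form is a monotone function of $\partial^2\phi$. Hence a negative eigenvalue of the Levi form at $x_0$ forces one at some nearby point of every $C^1$-close hypersurface.

A compact connected Levi-nondegenerate hypersurface in $\C^N$ is strongly pseudoconvex. It follows that a compact connected hypersurface in $\C^N$ that is not pseudoconvex is not a $C^1$ limit of Levi-nondegenerate ones, although its normal bundle is trivial.
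\end{Exa}

\begin{Exa}
Let $2\le d<n^2$, and let $A_1,\dots,A_d$ be linearly independent trace-free Hermitian forms on $\C^n$. Consider the quadric $\Im w_j=A_j(z,\bar z)$, $1\le j\le d$. Its bundles $H$ and $\cN$ are trivial. Its Levi form at $0$ is surjective, and the kernel contains an interior point of $V^+$. These properties persist under $C^2$-small deformations and exclude strong pseudoconvexity. So Theorems~\ref{t:spc} and \ref{t:type} fail in the $C^2$ topology.

For compact $M$ they do hold in $C^{1,\alpha}$ for every $\alpha<1$. Indeed, the proof then has finitely many steps, and in each of them the perturbation tends to $0$ in $C^1$ while remaining bounded in $C^2$.
\end{Exa}

\begin{Rem}
The conditions obtained here are open in the Whitney $C^\infty$ topology. If $M$ is real-analytic, the approximating embeddings can therefore be chosen real-analytic, by the density of real-analytic maps \cite{H}.
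\end{Rem}

\begin{Rem}
For $k_0\le3$, that is, for $d\le n^2(n+2)$, maximally nondegenerate submanifolds are totally nondegenerate in the sense of Beloshapka \cite{B}, and $k_0$ is also the least possible Bloom--Graham type. For larger $d$ we have optimized only the strong type. For $n=1$ hypothesis (B) fails, and we obtain strong pseudoconvexity but no control of the longer commutators. The corresponding questions for $n=1$, which concern Engel structures when $d=2$ and $(2,3,5)$-distributions when $d=3$, are not settled here.
\end{Rem}

\end{document}
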